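\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
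\newcommand{\fz}{\mathfrak z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Non-maximal orbits and central $L$-values]{Fourier coefficients of non-maximal orbits and non-vanishing of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Stone--von Neumann theorem allows one to exchange one unipotent period of an automorphic form for another. We use it to determine how much of a local generalized Whittaker quotient is detected by the corresponding global Fourier coefficient. For a generic cuspidal representation of $\Un(2k)$ and the orbit $(k,k)$, we show that at split places the whole quotient is detected.

We deduce a non-vanishing theorem in arbitrary rank. Let $\Pi_1,\dots,\Pi_r$ be conjugate self-dual cuspidal representations of general linear groups, of the same sign and of total degree $n\le 2m+2$. Then there are infinitely many conjugate self-dual cuspidal representations $\Sigma$ of $\GL_m$ such that $L(1/2,\Pi_i\times\Sigma)\neq0$ for all $i$. This was known for $n\le m+1$, and for $m=1$.
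\end{abstract}

\maketitle

\section{Introduction}

A nilpotent orbit of a reductive group determines a unipotent subgroup with a character. This gives a generalized Whittaker quotient of every local representation, and a Fourier coefficient of every automorphic form. The Stone--von Neumann theorem allows one to replace the subgroup by others without losing information. This technique, known as root exchange \cite{GRS}, was made systematic by Gomez, Gourevitch and Sahi \cite{GGS1,GGS2}, who developed its smooth Archimedean form in \cite{GGS3}.

The technique is most effective for the maximal orbits that carry a non-zero coefficient. Much less is known about the smaller orbits, and \cite[\S1]{GGS2} asks which of them carry one. Over a number field this is an arithmetic question. By the Gan--Gross--Prasad conjecture \cite{GGP}, the spectral decomposition of the coefficient attached to a hook partition is governed by central values of Rankin--Selberg $L$-functions.

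In this paper we study non-maximal coefficients of generic cusp forms on unitary groups. Theorem \ref{thmA} says that the coefficient of type $(k,k)$ on $\Un(2k)$ is as non-degenerate at split places as it can be. Theorem \ref{thmB} deduces that Bessel and Fourier--Jacobi periods over a subgroup of about half the rank are non-zero. The main result, Theorem \ref{thmC}, is the resulting non-vanishing of central $L$-values. It doubles the range of degrees in which such a statement was known.

\subsection{Statement of Theorem \ref{thmA}}
Let $E/F$ be a quadratic extension of number fields, $\A$ the adeles of $F$, and $\psi$ a non-trivial character of $\A/F$. For an $F$-group $R$ put $[R]=R(F)\backslash R(\A)$. Let $V$ be a Hermitian space over $E$, let $G=\Un(V)$, and let $\fg$ be its Lie algebra.

By a \emph{split set} we mean a finite non-empty set $S$ of finite places of $F$ that split in $E$, with a place of $E$ chosen above each. Put $F_S=\prod_{v\in S}F_v$. Then $G(F_S)=\GL(V_S)$, where $V_S$ is the product of the completions of $V$ at the chosen places. A cuspidal representation $\pi$ is always irreducible, unitary, and realized on smooth cusp forms. We write $\pi=\pi_S\otimes\pi^S$.

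For an $\sll_2$-triple $(e,h,f)$ in $\fg$, let $N=\exp\fg^h_{\ge2}$ and $\chi_f(\exp A)=\psi(\tr fA)$. The Fourier coefficient attached to $f$ is
\[
\cF_f(\varphi)=\int_{[N]}\varphi(u)\chi_f(u)^{-1}du .
\]
Each $\eta\in\pi^S$ gives a functional $\xi\mapsto\cF_f(\xi\otimes\eta)$ on the space of coinvariants $(\pi_S)_{N,\chi_f}$. For an Eulerian coefficient these functionals span at most a line. We prove that the opposite extreme occurs for the orbit $(k,k)$.

\begin{introthm}[See \S\ref{sec:A}]\label{thmA}
Let $G$ be quasi-split with $\dim V=2k\ge4$, and let $f$ be a regular nilpotent element of the Siegel Levi subalgebra $\mathfrak{gl}_k(E)$. Let $\pi$ be a globally generic cuspidal representation of $G(\A)$ and $S$ a split set. If $\xi\in\pi_S$ satisfies $\cF_f(\xi\otimes\eta)=0$ for all $\eta\in\pi^S$, then the image of $\xi$ in $(\pi_S)_{N,\chi_f}$ is zero.
\end{introthm}

\subsection{Statement of Theorem \ref{thmB}}\label{subsec:B}
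Let $V=X\perp Y$ with $\dim X=\ell$ and $\dim Y=m$. Let $(e_X,h_X,f_X)$ be an $\sll_2$-triple in $\operatorname{Lie}\Un(X)$ acting irreducibly on $X$. Put $H=\Un(Y)$, $\fd=\fg^{h_X}_{\ge1}$ and $D=\exp\fd$.

We define a space $\omega$ of functions on $[H\ltimes D]$. If $\ell$ is odd, $\omega$ is spanned by $\chi_{f_X}$, extended trivially to $H$. If $\ell$ is even, $D$ has a Heisenberg quotient with central character given by $\chi_{f_X}$, and $\omega$ is the corresponding Weil representation, realized on theta functions. It depends on a character $\mu$ of $\A_E^\times/E^\times$ extending the quadratic character of $E/F$. We fix $\mu$ once and for all.

For $\varphi\in\pi$ and $\theta\in\omega$ define the \emph{descent}
\[
\Phi_{\varphi,\theta}(g)=\int_{[D]}\varphi(ug)\overline{\theta(ug)}\,du,\qquad g\in H(\A).
\]
A cuspidal representation $\sigma$ of $H(\A)$ \emph{occurs in the descent} of $\pi$ if it is not orthogonal to all the $\Phi_{\varphi,\theta}$. This means that the Bessel period ($\ell$ odd) or the Fourier--Jacobi period ($\ell$ even) of \cite{GGP} is non-zero on $\pi\otimes\overline\sigma$.

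For a Bernstein component $\fs$ of $\GL_m(F_S)$ let $\fz_\fs$ be its ring of regular functions. For $z\in\fz_\fs$ and an irreducible $\tau$ in $\fs$, we write $z(\tau)$ for the value of $z$ at the cuspidal support of $\tau$.

\begin{introthm}[See \S\ref{sec:BC}]\label{thmB}
Let $G$ be quasi-split with $\dim V=2m+2$, $m\ge1$, and let $\pi$ be a globally generic cuspidal representation of $G(\A)$. Let $S$ be a split set, $\fs$ a Bernstein component of $\GL_m(F_S)$, and $0\ne z\in\fz_\fs$. Then there are data $X,Y,f_X$ as above, with $\dim Y=m$ and $H$ quasi-split, and a globally generic cuspidal representation $\sigma$ of $H(\A)$, such that $\sigma$ occurs in the descent of $\pi$, $\sigma_S$ lies in $\fs$, and $z(\sigma_S)\neq0$.
\end{introthm}

The proof shows in particular that $\pi$ has a non-zero Fourier coefficient for some rational orbit of type $(m+2,m)$. Such an orbit meets no proper Levi subalgebra of an $F$-parabolic.

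\subsection{Statement of Theorem \ref{thmC}}
A cuspidal representation $\Pi$ of $\GL_n(\A_E)$ is \emph{conjugate self-dual} if its Galois conjugate is its contragredient. Then exactly one of the Asai $L$-functions $L(s,\Pi,\mathrm{As}^{\pm})$ has a pole at $s=1$, and this defines the \emph{sign} of $\Pi$. Rankin--Selberg $L$-functions below are complete.

\begin{introthm}[See \S\ref{sec:BC}]\label{thmC}
Let $\Pi_i$, $1\le i\le r$, be pairwise non-isomorphic conjugate self-dual cuspidal representations of $\GL_{n_i}(\A_E)$, all of sign $\epsilon$. Let $m\ge1$ satisfy
\[
n:=n_1+\dots+n_r\le 2m+2 .
\]
Then there are infinitely many conjugate self-dual cuspidal representations $\Sigma$ of $\GL_m(\A_E)$, of sign $-\epsilon$, such that
\[
L(1/2,\Pi_i\times\Sigma)\ne0\qquad\text{for all }i .
\]
Moreover, for every split set $S$, the cuspidal supports of the local components $\Sigma_S$ are Zariski dense in every Bernstein component of $\GL_m(F_S)$.
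\end{introthm}

For example, one representation of $\GL_m$ gives non-zero central values for any two representations of $\GL_{m+1}$ of the same sign. Taking $m=2$, one can treat a representation of $\GL_6$, or three representations of $\GL_2$ simultaneously.

For $n\le m+1$ the non-vanishing follows from the Gan--Gross--Prasad conjecture in corank one and the Burger--Sarnak method \cite{BS,Pra}; see \cite{BLZZ}. For $m=1$ and $n\le4$ it is due to Jiang and Zhang \cite{JZ}, who also use Fourier coefficients and descent. Their paper is the closest predecessor of this one. To our knowledge the cases $m\ge2$, $m+1<n\le2m+2$ are new. Without self-duality, spectral reciprocity gives non-vanishing for $\GL_4\times\GL_2$ \cite{BLM}, and simultaneously for $\GL_{m+1}\times\GL_m$ and $\GL_{m-1}\times\GL_m$ \cite{JN}.

A rough count indicates the size of the new range. Over $\mathbb Q$ there are about $T^{m(m+1)/2}$ forms on $\Un(m)$ with spectral parameters of size $T$, and the conductor of $\prod_iL(s,\Pi_i\times\Sigma)$ is about $T^{2mn}$. This is the fourth power of the size of the family when $n=m+1$, and the eighth power when $n=2m+2$.

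\subsection{Scope of the results}
We do not treat $n>2m+2$, and we have no control of $\Sigma$ at non-split or Archimedean places. The question of \cite{GGS2} remains open for general orbits. The passage from periods to $L$-values is quoted from \cite{BC} for odd $m$ and from \cite{BLX} for even $m$. It is not used in Theorems \ref{thmA} and \ref{thmB}.

\subsection{Structure of the paper}
The results that we quote are collected in \S\ref{sec:prel}. In \S\ref{sec:ker} we attach to each unipotent period a subspace of $\pi_S$, and show that root exchange preserves it. In \S\ref{sec:convex} we compare the local models that occur, using a convex family of gradings. In \S\ref{sec:desc} we relate them to the descent. Theorem \ref{thmA} is proved in \S\ref{sec:A}, and Theorems \ref{thmB} and \ref{thmC} in \S\ref{sec:BC}.

\subsection{Ideas of the proofs}
Let $K\subset(\pi_S)_{N,\chi_f}$ be the joint kernel of the functionals in Theorem \ref{thmA}. There are two ways of splitting $V$ into two Jordan blocks of $f$ over $F$. The blocks can be isotropic, or they can be non-degenerate and orthogonal.

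The first splitting connects $\cF_f$ with the Whittaker coefficient. It shows that an integral transform of the local Whittaker functional vanishes on $K$. The second connects $\cF_f$ with the descent to $\Un(k)$, and brings in the Bernstein center of $\GL_k(F_S)$. The two splittings are not conjugate over $F$, but they are conjugate over $F_S$ by the centralizer of the $\sll_2$-triple. By weak approximation this local centralizer preserves $K$. So the two pieces of information can be combined, and the injectivity of the Kirillov model gives $K=0$.

The centralizer is $\Un(1,1)$. Fourier expansion along its unipotent subgroup raises the orbit $(k,k)$ to $(k+1,k-1)$, as in \cite{JLS}. Since $K=0$, we may apply this expansion to any local vector we like. This proves Theorem \ref{thmB} with $m=k-1$.

\section{Preliminaries}\label{sec:prel}

Fix a split set $S$. Subalgebras $\fc,\fl,\fn,\dots$ consist of nilpotent endomorphisms, and $C,L,N,\dots$ are the corresponding groups. For $f$ in $\fg$ or $\fg(F_S)$ put $\beta_f(A,B)=\tr(f[A,B])$. If $\fl$ is isotropic for $\beta_f$, then $\chi_f$ is a character of $L$, and we write $\pi_{\fl,f}$ for the $(L(F_S),\chi_f)$-coinvariants of $\pi_S$. Twisted coinvariants under a unipotent group form an exact functor. Local statements over $F_S$ are understood place by place.

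\subsection{The Stone--von Neumann theorem}

\begin{defn}
A \emph{Heisenberg pair} is a pair $(\fc,f)$ such that $[\fc,\fc]$ lies in the radical $\fn$ of $\beta_f|_\fc$. A \emph{polarization} is a maximal isotropic subspace of $\fc$. A subspace of $\fc$ is \emph{coisotropic} if it contains a polarization.
\end{defn}

We use the non-Archimedean counterpart of the equivalence of \cite{GGS3}.

\begin{thm}[{See \cite[\S2]{Wei}}]\label{thm:SvN}
Let $(\fc,f)$ be a Heisenberg pair over $F_S$, with a polarization $\fl$. The compactly induced representation $\rho=\ind_L^C\chi_f$ is irreducible and independent of $\fl$, and $\dim\rho_{L,\chi_f}=1$. Every smooth representation of $C$ on which $N$ acts by $\chi_f$ has the form $\rho\otimes M$ for a vector space $M$. Its subrepresentations are the $\rho\otimes M'$ with $M'\subset M$.
\end{thm}

Write $\pi_{\fn,f}=\rho\otimes M$. For polarizations $\fl,\fl'$ we obtain an isomorphism $\pi_{\fl',f}\cong M\cong\pi_{\fl,f}$, which we call an \emph{exchange}. Exchanges are canonical and transitive up to non-zero scalars, and these scalars will play no role. On equivariant functionals the exchange is
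\begin{equation}\label{=exch}
\lambda\mapsto\lambda',\qquad \lambda'(\xi)=\int_{(L\cap L')\backslash L'}\lambda(u\xi)\chi_f(u)^{-1}du ,
\end{equation}
where the integrand has compact support. We denote the common space by $\pi_{\fc,f}$. If $\fc'\subset\fc$ is coisotropic, then $(\fc',f)$ is a Heisenberg pair whose polarizations are polarizations of $\fc$. Hence $\pi_{\fc',f}=\pi_{\fc,f}$.

\subsection{Kirillov models and the Bernstein center}
Every smooth representation $\cE$ of $\GL_m(F_S)$ is the direct sum of its Bernstein components $\cE_\fs$. The ring $\fz_\fs$ is a domain and acts functorially on $\cE_\fs$ \cite{Ber}. We let it act by zero on the other components. Let $U_m\subset\GL_m$ be the upper unitriangular group, $\chi$ a non-degenerate character, and $\Gamma_m=\ind_{U_m}^{\GL_m}\chi$.

\begin{thm}[{\cite[\S4]{BH}, \cite[\S5]{Hel}}]\label{thm:BH}
For every $\fs$, the $\fz_\fs$-module $((\Gamma_m)_\fs)_{U_m,\chi}$ is free of rank one.
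\end{thm}

Let $\pi_v$ be an irreducible generic representation of $\GL_{m+\ell}(F_v)$, $\ell\ge1$, with Whittaker functional $W$. Consider the subgroup of $U_{m+\ell}$ whose off-diagonal entries lie in the last $\ell-1$ columns. Let $\cE_v$ be the coinvariants of $\pi_v$ under this subgroup, twisted by the Whittaker character. It is a representation of $\GL_m(F_v)$, embedded in the upper left corner.

\begin{thm}[{\cite[\S3]{BZ}, \cite{JS2}}]\label{thm:Kir}
\begin{enumerate}[(i)]
\item The map sending $\xi\in\cE_v$ to the function $W_\xi(g)=W(g\xi)$ on $\GL_m(F_v)$ is injective.
\item $\cE_v$ has a finite filtration whose smallest term is $\Gamma_m$. Each other subquotient is parabolically induced from $\tau\boxtimes\Gamma_j$, where $j<m$ and $\tau$ is a representation of $\GL_{m-j}(F_v)$ of finite length.
\end{enumerate}
\end{thm}

In the notation of \cite{BZ}, $\cE_v=(\Phi^-)^{\ell-1}\pi_v$. For $\ell=1$, part (i) is the injectivity of the Kirillov model. It says that $\pi_v$ has no non-zero non-generic submodule for the mirabolic group. This property is inherited under $\Phi^-$, because $\Phi^+\Phi^-$ is a subfunctor of the identity.

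\begin{lemma}\label{lem:ideal}
Let $\cE=\bigotimes_{v\in S}\cE_v$. For every $\fs$, the $\fz_\fs$-module $(\cE_\fs)_{U_m,\chi}$ is isomorphic to a non-zero ideal of $\fz_\fs$.
\end{lemma}

\begin{proof}
It is enough to treat a single place. Every non-zero submodule of $\Gamma_m$ has non-zero $(U_m,\chi)$-coinvariants. So $(\Gamma_m)_\fs$ is torsion-free over $\fz_\fs$, by Theorem \ref{thm:BH}.

Next we show that $\cE_\fs$ is torsion-free. Both $(\Gamma_m)_\fs$ and $\fz_\fs$ are graded by the valuation of the determinant, that is, by the weights of twisting by unramified characters. In Iwasawa coordinates, $W_\xi$ vanishes unless all $|a_i/a_{i+1}|$ and $|a_m|$ are bounded by a constant. Hence $W_\xi=\sum_{j\ge j_0}W_j$, where $W_j\in\Gamma_m$ is homogeneous of degree $j$. Let $0\ne\xi\in\cE_\fs$ and $0\ne z\in\fz_\fs$. The product of the lowest homogeneous terms of $z$ and $W_\xi$ is non-zero, and is the lowest term of $W_{z\xi}$. Thus $z\xi\ne0$.

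By exactness, $(\cE_\fs)_{U_m,\chi}$ is torsion-free too. Each representation $\tau\boxtimes\Gamma_j$ in Theorem \ref{thm:Kir}(ii) has non-zero annihilator in the ring of each Bernstein component of the Levi subgroup. Finitely many of these components induce to $\fs$, and their rings are domains finite over $\fz_\fs$. So some non-zero $z_0\in\fz_\fs$ kills $(\cE/\Gamma_m)_\fs$. Multiplication by $z_0$ embeds the non-zero module $(\cE_\fs)_{U_m,\chi}$ in $((\Gamma_m)_\fs)_{U_m,\chi}\cong\fz_\fs$.
\end{proof}

\subsection{Base change and periods}
A \emph{generic parameter of degree $n$} is an isobaric sum, of total degree $n$, of pairwise non-isomorphic conjugate self-dual cuspidal representations of sign $(-1)^{n-1}$.

\begin{thm}[{\cite{KK1,KK2,CPS,GRS}}]\label{thm:BC}
Let $\Un(n)$ be quasi-split.
\begin{enumerate}[(i)]
\item Every globally generic cuspidal representation $\sigma$ of $\Un(n)$ has a base change $\mathrm{BC}(\sigma)$, which is a generic parameter of degree $n$. It is compatible with local base change at the unramified places and at the finite split places. In particular $\mathrm{BC}(\sigma)_S\cong\sigma_S$.
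\item Every generic parameter of even degree $n$ is the base change of a globally generic cuspidal representation of $\Un(n)$.
\end{enumerate}
\end{thm}

By (i) and strong multiplicity one for isobaric representations \cite{JS1}, we have
\begin{equation}\label{=smo}
\sigma,\sigma'\text{ globally generic and cuspidal},\quad \sigma^S\cong\sigma'^S\quad\Longrightarrow\quad\sigma_S\cong\sigma'_S .
\end{equation}

\begin{thm}[{\cite{BC} for odd $\ell$, \cite{BLX} for even $\ell$}]\label{thm:GGP}
In the setting of \S\ref{subsec:B}, let $\pi$ and $\sigma$ be cuspidal representations whose base changes are generic parameters. If $\sigma$ occurs in the descent of $\pi$, then
\[
L\big(1/2,\mathrm{BC}(\pi)\times\mathrm{BC}(\sigma)^\vee\otimes\nu\big)\neq0,
\]
where $\nu=1$ for odd $\ell$ and $\nu=\mu^{-1}$ for even $\ell$.
\end{thm}

\section{Local kernels of unipotent periods}\label{sec:ker}

Let $\pi$ be a cuspidal representation of $G(\A)$. For $f\in\fg$ and an isotropic $F$-subalgebra $\fn$, let $\cF_{\fn,f}$ be the period over $[N]$ against $\chi_f^{-1}$, and put
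\[
K(\fn,f)=\{\xi\in\pi_S\mid \cF_{\fn,f}(\xi\otimes\eta)=0\text{ for all }\eta\in\pi^S\}.
\]
This space contains the kernel of $\pi_S\to\pi_{\fn,f}$, so we also regard it as a subspace of $\pi_{\fn,f}$.

\begin{lemma}\label{lem:K}
\begin{enumerate}[(i)]
\item For $\gamma\in G(F)$ we have $K(\operatorname{Ad}(\gamma)\fn,\operatorname{Ad}(\gamma)f)=\gamma_SK(\fn,f)$. If an $F$-subgroup $R$ preserves $N$ and $\chi_f|_N$, and $R(F)$ is dense in $R(F_S)$, then $K(\fn,f)$ is $R(F_S)$-stable.
\item Let $\fn'\supset\fn$ be an isotropic $F$-subalgebra with $[\fn',\fn']\subset\fn$. Then, inside $\pi_S$,
\[
K(\fn,f)=\bigcap_{f'\in f+\fn^\perp}K(\fn',f').
\]
\item Let $(\fc,f)$ be a Heisenberg pair over $F$, with rational polarizations $\fl,\fl'$. Then the exchange identifies $K(\fl,f)$ with $K(\fl',f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first claim holds because automorphic forms are left $G(F)$-invariant and $\gamma^S$ acts bijectively on $\pi^S$. For the second, let $r\in R(F_S)$ and $\xi\in\pi_S$. By smoothness and density, $r\xi=\gamma_S\xi$ for some $\gamma\in R(F)$.

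(ii) The function $u\mapsto\cF_{\fn,f}(u\varphi)\chi_f(u)^{-1}$ is continuous on the compact abelian group $N(\A)N'(F)\backslash N'(\A)$. Its Fourier coefficients are the $\cF_{\fn',f'}(\varphi)$. By (i), applied to $R=N'$, we have $\xi\in K(\fn,f)$ if and only if this function vanishes identically for all $\varphi=\xi\otimes\eta$.

(iii) Let $\fn$ be the radical of $\beta_f|_\fc$. The group $C(F)$ permutes transitively the characters of $[L]$ that extend $\chi_f|_N$. By (i) and (ii), $K(\fn,f)$ is therefore the largest $C(F_S)$-stable subspace of $K(\fl,f)$. Write $\pi_{\fn,f}=\rho\otimes M$, and let $M_\fl\subset M$ correspond to $K(\fl,f)\subset\pi_{\fl,f}$. By Theorem \ref{thm:SvN}, $K(\fn,f)=\rho\otimes M_\fl$. Hence $M_\fl$ does not depend on $\fl$.
\end{proof}

Thus a Heisenberg pair over $F$ defines a subspace $K(\fc,f)\subset\pi_{\fc,f}$. It does not change when $\fc$ is replaced by a rational coisotropic subspace.

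\section{A convex family of Heisenberg pairs}\label{sec:convex}

This section is local. We will join certain subgroups by different chains of exchanges, and we need the resulting isomorphisms to agree. For this we replace the one-parameter deformations of \cite{GGS1,GGS3} by a family over a convex set.

Let $\pi_S$ be irreducible and generic. Let $(e,h,f)$ be an $\sll_2$-triple in $\mathfrak{gl}(V_S)$, and let $V_S=X\oplus Y$ be a decomposition into irreducible submodules of dimensions $\ell\ge m\ge1$, with $\ell\ge2$. Write $f=f_X+f_Y$ and $h=h_X+h_Y$. Choose weight bases $x_1,\dots,x_\ell$ and $y_1,\dots,y_m$ with $fx_j=x_{j+1}$ and $fy_i=y_{i+1}$. Let $\fu_X,\fu_Y$ be the strictly upper triangular subalgebras, and put $\fo=\Hom(X,Y)\oplus\Hom(Y,X)$. We write $E_{y_i,x_j}$ for the matrix unit that sends $x_j$ to $y_i$, and similarly $E_{x_j,y_i}$.

\subsection{Transport}
Let
\[
\cP=\{w\in\R^m\mid |w_i|<\ell,\ \ 0<w_i-w_{i+1}\le2\}.
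\]
For $w\in\cP$ give $x_j$ the weight $\ell+1-2j$ and $y_i$ the weight $w_i$. This grades $\mathfrak{gl}(V_S)$. Put
\[
\fc_w=\fu_X\oplus\fu_Y\oplus\fo_{\ge1}.
\]
If $\ell-2b<w_i<\ell-2b+2$ for an integer $b$, then
\begin{equation}\label{=thr}
E_{y_i,x_j}\in\fc_w\iff j>b,\qquad E_{x_j,y_i}\in\fc_w\iff j<b .
\end{equation}
In this case we call $b$ the \emph{threshold} of $i$.

\begin{lemma}\label{lem:family}
$(\fc_w,f)$ is a Heisenberg pair with radical $\fn_w=\fu_X\oplus\fu_Y\oplus\fo_{>1}$. For $w'\in\cP$ close to $w$, $\fc_{w'}$ is a coisotropic subspace of $\fc_w$.
\end{lemma}

\begin{proof}
The weights of $\fu_X\oplus\fu_Y$ are positive, and those of $f$ are at least $-2$. It follows that $[\fc_w,\fc_w]\subset\fn_w$ and $\beta_f(\fc_w,\fn_w)=0$.

An element of the radical of $\beta_f|_{\fo_1}$ commutes with the component of $f$ of weight $-2$, which acts on $X$ by $f_X$. A non-zero map $Y\to X$ with this property has $x_\ell$ in its image. A non-zero map $X\to Y$ with this property is non-zero on $x_1$. If such a map has weight $1$, then $w_i=-\ell$, respectively $w_i=\ell$, for some $i$. This is excluded, so the radical is $\fn_w$.

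For each $i$, either exactly one weight of $X$ is at distance less than $1$ from $w_i$ and none is at distance $1$, or none is at distance less than $1$ and exactly two are at distance $1$. Hence $\dim\fo_{\ge1}+\dim\fo_{>1}=2m(\ell-1)$. So the dimension of a polarization is independent of $w$. Finally, $\fc_{w'}\subset\fc_w$ for $w'$ close to $w$.
\end{proof}

By the lemma and the transitivity of exchanges, the spaces $\pi_{\fc_w,f}$ form a local system on $\cP$, up to scalars. Since $\cP$ is convex, transport between two points is independent of the path, up to a scalar. We denote the common space by $M$. Three kinds of points will be used.

The \emph{neutral point} is $h_Y=(m-1,m-3,\dots,1-m)$. There $\fc_w=\fg^h_{\ge1}$, so $M$ is the generalized Whittaker quotient of $\pi_S$ attached to $f$.

The \emph{corner} is the convex set where all $w_i>\ell-2$. There all thresholds are $1$. In the ordered basis $y_1,\dots,y_m,x_1,\dots,x_\ell$, the algebra $\fc_w$ consists of the strictly upper triangular matrices whose column $x_1$ is zero. Consider a non-zero Whittaker functional on $\pi_S$ for the upper unitriangular group and a non-degenerate character extending $\chi_f|_{C_w}$. It defines an element of $M^*$, which we call a \emph{Whittaker element} for $(X,Y)$.

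The \emph{descent points} are the $\varepsilon h_Y$ with $\varepsilon>0$ small. We describe them next.

\subsection{The local descent}
Let $H_S=\GL(Y)$ and $\fd=\fg^{h_X}_{\ge1}$. Let $\omega_S$ be the local version of the representation $\omega$ of \S\ref{subsec:B}, and put
\[
\cD=(\pi_S\otimes\overline{\omega}_S)_{D}.
\]
This is a smooth representation of $H_S$. As a vector space it is $\pi_{\fd,f_X}$. Explicitly, let $\fl_0$ be a polarization of $\fd$ and realize $\omega_S$ on $\ind_{L_0}^D\chi_{f_X}$. Then the isomorphism $\cD\cong\pi_{\fl_0,f_X}$ is
\begin{equation}\label{=D}
\xi\otimes\overline\Theta\mapsto\int_{L_0\backslash D}\overline{\Theta(u)}\,u\xi\,du .
\end{equation}
The stabilizer of $\fl_0$ in $H_S$ acts on the functional $\Theta\mapsto\Theta(1)$ by a character, which is trivial on unipotent elements. So \eqref{=D} is equivariant for this stabilizer up to such a character.

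At a descent point, the polarizations of $\fc_w$ have the form $\fu_Y\oplus\fl_0$, with $\fl_0$ a $U_Y$-stable polarization of $\fd$. Hence
\[
M=\cD_{U_Y,\chi_{f_Y}} .
\]
In particular $M=\bigoplus_\fs M_\fs$, and $M_\fs$ is a $\fz_\fs$-module. This structure depends only on the triple and the decomposition $X\oplus Y$. It is compatible with conjugation of these data by $\GL(V_S)$.

\begin{prop}\label{prop:local}
\begin{enumerate}[(i)]
\item A Whittaker element, viewed as a functional on $\cD$, does not vanish on any non-zero $H_S$-submodule.
\item Each $M_\fs$ is isomorphic to a non-zero ideal of $\fz_\fs$.
\end{enumerate}
\end{prop}

\begin{proof}
For an integer $0\le j\le\ell-1$ put $\fd_j=\fu_X\oplus\fo_{\ge1}$, where all the $y_i$ are given weight $j$. As in Lemma \ref{lem:family}, $(\fd_j,f_X)$ is a Heisenberg pair. If $j\not\equiv\ell\pmod 2$, then $\fd_j$ is a polarization of its neighbors in this sequence. We have $\fd_0=\fd$, and $\pi_{\fd_{\ell-1},f_X}$ is the module $\cE$ of Lemma \ref{lem:ideal}. Successive exchanges therefore give an isomorphism $\cD\cong\cE$. Since all the $\fd_j$ are $H_S$-stable, it is $H_S$-equivariant up to a character.

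Now follow the path $w=(t,\dots,t)+\varepsilon h_Y$, $0\le t\le\ell-1$, from a descent point to the corner. Let $j$ be an integer nearest to $t$. Then the polarizations of $\fc_w$ have the form $\fu_Y\oplus\fl_0$, with $\fl_0$ a polarization of $\fd_j$. The exchange between two such algebras is given by the same integral \eqref{=exch} as the exchange between the corresponding algebras $\fl_0$. So transport along this path is the map induced by $\cD\cong\cE$ on $(U_Y,\chi_{f_Y})$-coinvariants.

Both claims now follow from Theorem \ref{thm:Kir}(i) and Lemma \ref{lem:ideal}, since neither is affected by twisting with a character.
\end{proof}

\section{The global descent}\label{sec:desc}

Let $\pi$ be globally generic and cuspidal. Suppose that the triple of \S\ref{sec:convex} lies in $\fg$, and that the decomposition comes from an orthogonal decomposition $V=X\perp Y$ over $E$. Then $H=\Un(Y)$ is quasi-split. Let
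\[
\cW(\Phi)=\int_{[U_Y]}\Phi(u)\chi_{f_Y}(u)^{-1}du
\]
be its Whittaker coefficient. The descent map is $H(\A)$-equivariant and factors through $\cD\otimes(\pi^S\otimes\overline\omega^S)$. We write $\Phi_{\xi,\eta}$ for the descent of $\xi\otimes\eta$, where $\xi\in\cD$ and $\eta\in\pi^S\otimes\overline\omega^S$. Put $K=K(\fg^h_{\ge1},f)\subset M$.

\begin{prop}\label{prop:desc}
The image of $\xi\in\cD$ in $M$ lies in $K$ if and only if $\cW(\Phi_{\xi,\eta})=0$ for all $\eta$.
\end{prop}

\begin{proof}
Along the segment $w=th_Y$, $0<t\le1$, the algebra $\fc_w$ is a sum of joint eigenspaces of $h_X$ and $h_Y$. It is therefore defined over $F$. By Lemma \ref{lem:K}(iii), transport identifies $K$ with $K(\fl,f)$, where $\fl=\fu_Y\oplus\fl_0$ is a rational polarization at a descent point.

Realize $\omega$ on the space of $(L_0(\A),\chi_{f_X})$-equivariant functions $\Theta$ on $D(\A)$ that are Schwartz modulo $L_0(\A)$. The theta function $\theta$ is obtained by summing over $L_0(F)\backslash D(F)$, and $U_Y(\A)$ fixes evaluation at $1$. Unfolding the sum gives
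\[
\cW(\Phi_{\varphi,\theta})=\int_{L_0(\A)\backslash D(\A)}\cF_{\fl,f}(u\varphi)\,\overline{\Theta(u)}\,du .
\]
Let $\xi'\in\pi_S$ represent the image of $\xi$ under \eqref{=D}. For $\eta=\eta'\otimes\overline{\Theta^S}$ the formula becomes
\[
\cW(\Phi_{\xi,\eta})=\int_{L_0(\A^S)\backslash D(\A^S)}\cF_{\fl,f}(\xi'\otimes u\eta')\,\overline{\Theta^S(u)}\,du .
\]
This vanishes for all $\eta'$ and $\Theta^S$ if and only if $\xi'\in K(\fl,f)$.
\end{proof}

Call a Bernstein component of $\GL_m(F_S)$ \emph{partly cuspidal} if its factor at some place consists of supercuspidal representations. Fix an orthogonal decomposition of $L^2_{\rm cusp}([H])$ into irreducible subspaces $\sigma$, and write $\Phi_\sigma$ for the components of a function $\Phi$.

\begin{lemma}\label{lem:exp}
Let $\fs$ be partly cuspidal, $\xi\in\cD_\fs$, and $\Phi=\Phi_{\xi,\eta}$. Then $\Phi$ is a smooth vector in $L^2_{\rm cusp}([H])$, and $\Phi_\sigma=0$ unless $\sigma_S$ lies in $\fs$. For $z\in\fz_\fs$ we have
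\[
\cW(\Phi_{z\xi,\eta})=\sum_\sigma z(\sigma_S)\,\cW(\Phi_\sigma).
\]
\end{lemma}

\begin{proof}
The constant terms of $\Phi$ factor through Jacquet modules at a place where $\fs$ is supercuspidal, so they vanish. Also $\Phi$ has uniform moderate growth, and the center of $H$ is anisotropic. Hence $\Phi$ and its derivatives are rapidly decreasing \cite[\S I.2]{MW}. The projections to the spaces $\sigma$ commute with the Bernstein center. Finally, by the Sobolev inequality, the expansion of a smooth vector converges uniformly on compact sets, so $\cW$ may be applied term by term.
\end{proof}

\section{The orbit $(k,k)$}\label{sec:A}

Let $G,\pi,f$ be as in Theorem \ref{thmA}, and complete $f$ to a triple $(e,h,f)$ in the Siegel Levi subalgebra. Then $V=V_k\otimes P$, where $V_k$ is the irreducible $\sll_2$-module of dimension $k$ and $P$ is a hyperbolic $(-1)^{k-1}$-Hermitian plane. The centralizer of the triple is $R=\Un(P)$. It has weak approximation, by the Cayley transform. The group $R(F_S)=\GL_2(F_S)$ acts transitively on the ordered decompositions of $V_S$ into two irreducible $\sll_2$-modules.

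Write $P$ as a sum of two isotropic lines. This gives $V=X'\oplus Y'$ with $X',Y'$ isotropic. Let $Z\in\operatorname{Lie}R$ act by $1/2$ on $Y'$ and by $-1/2$ on $X'$. For $0\le a\le k$ define an isotropic $F$-subalgebra
\[
\fq_a=\fg^{h+2aZ}_{\ge2}.
\]
In bases of $X'_S$ and $Y'_S$ as in \S\ref{sec:convex}, it is spanned over $F_S$ by $\fu_{X'}$, $\fu_{Y'}$ and
\begin{equation}\label{=q}
E_{y_i,x_j}\quad(j>i-a),\qquad E_{x_j,y_i}\quad(j<i-a).
\end{equation}
Thus $\fq_0=\fg^h_{\ge2}=\fg^h_{\ge1}$, and $\fq_k$ is the nilradical of a Borel subalgebra. The algebra $\fq_{k-1}$ is obtained from $\fq_k$ by deleting the simple root $E_{y_k,x_1}$.

For $1\le a\le k-1$ we have a rational Heisenberg pair $(\fq_a+\fq_{a-1},f)$, where
\begin{equation}\label{=c}
\fq_a+\fq_{a-1}=\fg^{h+(2a-1)Z}_{\ge1}=(\fq_a\cap\fq_{a-1})\oplus\fw_a^+\oplus\fw_a^- .
\end{equation}
Here $\fw^\pm_a$ is the part of weight $1$ on which $\operatorname{ad}Z=\pm1$. Both spaces are isotropic. The space $\fw_a^-$ is spanned by the $E_{x_{i-a},y_i}$ and has positive $h$-weight, so $\operatorname{ad}f$ is injective on it. Hence $\fq_a$ and $\fq_{a-1}\oplus\fr_a$ are polarizations, where $\fr_a$ is the centralizer of $f$ in $\fw_a^+$.

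\begin{prop}\label{prop:delta}
For every split set $S$ and every decomposition $V_S=X\oplus Y$ into irreducible $\sll_2$-modules, some Whittaker element for $(X,Y)$ vanishes on $K(\fq_0,f)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:K}(i), $K(\fq_0,f)$ is $R(F_S)$-stable. So we may assume that $(X,Y)=(X'_S,Y'_S)$.

After conjugating by a rational torus element, we may assume that $\pi$ is generic for the character $\chi_{f+f_1}$ of $\exp\fq_k$, where $f_1$ is a rational vector in the root space opposite to $E_{y_k,x_1}$. By local uniqueness of Whittaker functionals, $K(\fq_k,f+f_1)$ is the kernel of the Whittaker functional $W$ of $\pi_S$. By Lemma \ref{lem:K}(ii), $W$ vanishes on $K(\fq_{k-1},f)$.

We now run the deformation of \cite{GGS1} backwards. Put $\lambda_{k-1}=W$ and
\begin{equation}\label{=lambda}
\lambda_{a-1}(\xi)=\int_{\fw_a^-(F_S)}\lambda_a(\exp(A)\xi)\,dA .
\end{equation}
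This is the exchange from $\fq_a$ to $\fq_{a-1}\oplus\fr_a$. Suppose that $\lambda_a$ vanishes on $K(\fq_a,f)$. By Lemma \ref{lem:K}(iii), $\lambda_{a-1}$ vanishes on $K(\fq_{a-1}\oplus\fr_a,f)$, which contains $K(\fq_{a-1},f)$ by Lemma \ref{lem:K}(ii). Hence $\lambda_0$ vanishes on $K(\fq_0,f)$.

It remains to see that $\lambda_0$ is the transport of $W$ from the corner of $\cP$. Choose $k>b_1>\dots>b_k>k-1$ and consider the path
\[
w_i(t)=\min(k+1-2i+t,\ b_i),\qquad 0\le t\le2k-2 .
\]
It lies in $\cP$ and joins the neutral point to the corner. For $|t-2a|<1$ the threshold of $i$ is $\max(1,i-a)$. By \eqref{=thr} and \eqref{=q}, $\fc_{w(t)}$ is then the algebra $\fq_a'$ obtained from $\fq_a$ by deleting all $E_{y_i,x_1}$. Now $\fw_a^-$ is a complement to $\fq'_a\cap\fq'_{a-1}$ in $\fq'_{a-1}$. So transport across $t=2a-1$ is also given by \eqref{=lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
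Choose an orthogonal basis of $P$. It gives an orthogonal decomposition $V=X\perp Y$ with $\ell=m=k$, to which \S\ref{sec:desc} applies. We must show that $K=K(\fq_0,f)\subset M$ is zero.

Choose a split place $v_0\notin S$ and a supercuspidal Bernstein component $\fs_0$ of $\GL_k(F_{v_0})$. Let $S'=S\cup\{v_0\}$, and let $\cD_0$ be the $\fs_0$-component of the local descent at $v_0$. Call $\eta\in\pi^S\otimes\overline\omega^S$ \emph{cuspidal} if its image in the $D(F_{v_0})$-coinvariants lies in $\cD_0\otimes\pi^{S'}\otimes\overline\omega^{S'}$. For such $\eta$, Lemma \ref{lem:exp} for $S'$ applies to all the functions $\Phi_{\xi,\eta}$, $\xi\in\cD$.

\emph{Step 1: eigenfunctionals that vanish on $K$.} Let $\sigma$ be a globally generic cuspidal representation of $H(\A)$. Let $p$ be the orthogonal projection of $L^2_{\rm cusp}([H])$ onto its $\sigma^S$-isotypic subspace for $H(\A^S)$. For cuspidal $\eta$ define $\lambda_{\sigma,\eta}\in M^*$ by
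\[
\lambda_{\sigma,\eta}(\xi)=\cW(p\,\Phi_{\xi,\eta}).
\]
Only globally generic constituents of the isotypic subspace contribute to $\cW$. By \eqref{=smo} they all have the component $\sigma_S$ at $S$. So $\lambda_{\sigma,\eta}$ transforms under the Bernstein center by the character attached to $\sigma_S$.

We claim that $\lambda_{\sigma,\eta}$ vanishes on $K$. Let $\xi\in\cD$ have image in $K$, and put $\Phi=\Phi_{\xi,\eta}$. By Proposition \ref{prop:desc}, $\cW(g\Phi)=0$ for all $g\in H(\A^S)$. Let $\mathcal H$ be the closed span of these translates in $L^2$. It contains $p\Phi$, since an isotypic projection preserves every closed invariant subspace. All of $\mathcal H$ is fixed by one open subgroup of $H(F_S)$. So for $\alpha\in C_c^\infty(H(\A^S))$ the functional $\Psi\mapsto\cW(\alpha*\Psi)$ is continuous on $\mathcal H$, and hence is zero. Letting $\alpha$ run through an approximate identity gives $\cW(p\Phi)=0$.

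\emph{Step 2: density of their characters.} Fix a Bernstein component $\fs$ of $\GL_k(F_S)$. Let $\mathcal X$ be the set of cuspidal supports of those $\sigma_S$ in $\fs$ for which some $\lambda_{\sigma,\eta}$ is non-zero. Suppose that a non-zero $z\in\fz_\fs$ vanishes on $\mathcal X$. Group the expansion of Lemma \ref{lem:exp} by isotypic subspaces. This gives $\cW(\Phi_{z\xi,\eta})=0$ for all $\xi\in\cD_\fs$ and all cuspidal $\eta$.

By Propositions \ref{prop:desc} and \ref{prop:delta}, both applied to $S'$, a Whittaker element then vanishes on the $H(F_{S'})$-submodule $z\cD_\fs\otimes\cD_0$. This submodule is non-zero by Proposition \ref{prop:local}(ii), which contradicts Proposition \ref{prop:local}(i). Hence $\mathcal X$ is Zariski dense in $\fs$.

\emph{Step 3: conclusion.} Identify $M_\fs$ with a non-zero ideal $I\subset\fz_\fs$. At a point outside the zero set of $I$, every eigenfunctional on $I$ is a multiple of evaluation. By Step 1, the $\fs$-component of an element of $K$ therefore vanishes at every point of $\mathcal X$. By Step 2 it is zero. Since $\fs$ was arbitrary, $K=0$.
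\end{proof}

\section{Periods and central values}\label{sec:BC}

\begin{proof}[Proof of Theorem \ref{thmB}]
Adding a place to $S$, we may assume that $\fs$ is partly cuspidal. Put $k=m+1$ and keep the notation $f,R,Z,\fq_a$ of \S\ref{sec:A}.

Choose a triple $(e',2Z,f')$ in $\operatorname{Lie}R$, so that $\fr_1=Fe'$. Put $\fl=\fq_0\oplus Fe'$, and $f_d=f+df'$ for $d\in F_S$. The group $\exp(F_Se')$ acts smoothly on $\pi_{\fq_0,f}$. By Fourier transform, $\pi_{\fq_0,f}$ is a module over $C_c^\infty(F_S)$, and its fiber at $d$ is
\[
M^d:=\pi_{\fl,f_d}.
\]

Let $d\in F_S^\times$. Then $(e+d^{-1}e',\,h+2Z,\,f_d)$ is an $\sll_2$-triple. By the Clebsch--Gordan formula it decomposes $V_S$ uniquely as $X_d\oplus Y_d$, with irreducible summands of dimensions $m+2$ and $m$. Its neutral point in \S\ref{sec:convex} has $\fc_w=\fq_1$.

The element $f'$ has weight $-1$ for $h+Z$. So by \eqref{=c} the forms $\beta_{f_d}$ and $\beta_f$ agree on $\fq_0+\fq_1$. Thus $(\fq_0+\fq_1,f_d)$ is a Heisenberg pair with polarizations $\fl$ and $\fq_1$. The exchange identifies $M^d$ with the space $M$ of \S\ref{sec:convex} for $f_d$. In particular the subspace $zM^d_\fs$ is defined, and it is non-zero by Proposition \ref{prop:local}(ii).

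Let $T\cong F_S^\times$ be the subgroup of $R(F_S)$ acting trivially on $Y'_S$ and by scalars on $X'_S$. It preserves $\fq_0$, $\fq_1$ and $\fl$, and $t\in T$ conjugates the triple of $f_1=f+f'$ to that of $f_t$. All the constructions above are compatible with conjugation. So $t$ maps $zM^1_\fs$ onto $zM^t_\fs$.

Choose $\xi_1\in\pi_{\fq_0,f}$ whose image in $M^1$ is a non-zero element of $zM_\fs^1$. Let $T_0\subset F_S^\times$ be a compact open subgroup of $T$ fixing $\xi_1$. Let $\xi$ be the product of $\xi_1$ with the characteristic function of $T_0$. Then $\xi\neq0$. Its image in $M^d$ is zero for $d\notin T_0$, and lies in $zM_\fs^d$ for $d\in T_0$.

By Theorem \ref{thmA}, $\xi\notin K(\fq_0,f)$. By Lemma \ref{lem:K}(ii), there is $d\in F$ such that the image of $\xi$ in $M^d$ is not in $K(\fl,f_d)$. Necessarily $d\in T_0$, so $d\in F^\times$. By Lemma \ref{lem:K}(iii),
\[
zM^d_\fs\not\subset K(\fq_1,f_d).
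\]

The triple of $f_d$ is now rational. Its isotypic components give an orthogonal decomposition $V=X\perp Y$ with $\dim Y=m$, so \S\ref{sec:desc} applies. By Proposition \ref{prop:desc}, there are $\xi'\in\cD_\fs$ and $\eta$ with $\cW(\Phi_{z\xi',\eta})\ne0$. Put $\Phi=\Phi_{\xi',\eta}$. By Lemma \ref{lem:exp}, there is a cuspidal $\sigma$ with $\sigma_S$ in $\fs$ and
\[
z(\sigma_S)\,\cW(\Phi_\sigma)\ne0 .
\]
Since $\cW(\Phi_\sigma)\ne0$, the representation $\sigma$ is globally generic. Since $\Phi_\sigma\neq0$, it occurs in the descent of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Twisting by $\mu$ changes the sign. Replacing the $\Pi_i$ by $\Pi_i\otimes\mu$ and $\Sigma$ by $\Sigma\otimes\mu^{-1}$, we may assume that $\epsilon=-1$. There are infinitely many conjugate self-dual characters of sign $-1$. Adding some of them to the list, we may assume that $n=2m+2$. Then $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ is a generic parameter. By Theorem \ref{thm:BC}(ii), $\Pi=\mathrm{BC}(\pi)$ for a globally generic cuspidal representation $\pi$ of the quasi-split group $\Un(2m+2)$.

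Let $S$ be a split set, $\fs$ a Bernstein component and $0\ne z\in\fz_\fs$. After adding a place to $S$ we may assume that $\fs$ is partly cuspidal. Let $\sigma$ be given by Theorem \ref{thmB}. By Theorem \ref{thm:BC}(i), the isobaric representation $\mathrm{BC}(\sigma)$ has a supercuspidal local component, so it is cuspidal. Its sign is $(-1)^{m-1}$. Put
\[
\Sigma=\mathrm{BC}(\sigma)^\vee\otimes\nu,
\]
with $\nu$ as in Theorem \ref{thm:GGP} for $\ell=m+2$. Then $\Sigma$ is conjugate self-dual and cuspidal, of sign $+1$. By Theorem \ref{thm:GGP},
\[
\prod_iL(1/2,\Pi_i\times\Sigma)\neq0 .
\]
Each $L(s,\Pi_i\times\Sigma)$ is holomorphic at $1/2$, so each factor is non-zero.

Finally, $\Sigma_S=\sigma_S^\vee\otimes\nu_S$ and $z(\sigma_S)\ne0$. The map $\tau\mapsto\tau^\vee\otimes\nu_S$ induces an automorphism of the variety of cuspidal supports, and $\fs$ and $z$ were arbitrary. This proves the Zariski density. Bernstein components of $\GL_m(F_S)$ have positive dimension, so there are infinitely many $\Sigma$.
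\end{proof}

\end{document}
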